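\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\sss}{\subsubsection}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bW}{\mathbb W}
\newcommand{\bB}{\mathbb B}
\newcommand{\bE}{\mathbb E}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sW}{\mathsf W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
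\newcommand{\ii}{\mathrm i}
\newcommand{\ck}{\check\kappa}
\newcommand{\md}{\text{-}\mathrm{mod}}
\newcommand{\bimod}{\text{-}\mathrm{bimod}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\title{Local quantum geometric Langlands in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every connected reductive group and every nondegenerate level, we prove the depth zero part of the local quantum geometric Langlands conjecture in the de Rham setting. That is, we identify the 2-categories of depth zero categorical representations of Langlands dual loop groups at dual levels. The identification matches Iwahori and spherical invariants, and it exchanges the Kac--Moody and Whittaker models.

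It comes from a monoidal equivalence of universal affine Hecke categories, in which the monodromy varies algebraically. This equivalence categorifies Cherednik's duality for double affine braid groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero, with dual group $\check G$ and loop group $LG$. The local quantum geometric Langlands conjecture predicts that $LG$ and $L\check G$ have the same categorical representations, once they are placed at dual levels.

In this paper we prove the conjecture in depth zero. No hypothesis is made on the group or on the nondegenerate level, and no finiteness condition is imposed on the monodromy. After some background, the results are stated in Sections \ref{ss:results} and \ref{ss:apps}.

\subsection{Some context and motivation}

\sss{The local conjecture}
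A level is an invariant symmetric bilinear form $\kappa$ on $\mathfrak g$. We measure it from the critical level, so the category $D_\kappa(LG)$ of twisted D-modules and the affine algebra $\widehat{\mathfrak g}_\kappa$ are attached to the form $\kappa+\kappa_{\mathrm{crit}}$. Assume that $\kappa$ is nondegenerate, and regard it as an isomorphism $\ft\to\ft^*$ for a maximal torus $T$. Its inverse defines a level $\ck$ for $\check G$.

Write $LG\md_\kappa$ for the 2-category of $D_\kappa(LG)$-modules. The conjecture, for which we refer to Gaitsgory \cite{Ga}, asks for an equivalence
\[ LG\md_\kappa\simeq L\check G\md_{-\ck}. \]
It should match invariants for the Iwahori subgroups and for the arc subgroups, and exchange Kac--Moody representations with Whittaker D-modules.

\sss{Fixed monodromy}
The known results treat one monodromy at a time. Let $I\subset LG$ be an Iwahori subgroup. Campbell, Dhillon and Raskin \cite{CDR} compared Kac--Moody representations with Whittaker D-modules on the affine flag variety and the affine Grassmannian, at levels whose denominators avoid the bad primes. Dhillon, Li, Yun and Zhu \cite{DLYZ} identified, for each $\theta\in\ft^*$, the Hecke category $D_\kappa((I,\theta)\bs LG/(I,\theta))$ with its dual counterpart. They describe both by Soergel bimodules for the integral Weyl group of $\theta$.

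\sss{Varying monodromy}
Depth zero representations are governed by all D-modules on $I^+\bs LG/I^+$, where $I^+$ is the pro-unipotent radical of $I$. This category lives over $\ft^*$, and \cite{DLYZ} describes it in the formal neighborhood of each closed point. Those descriptions do not assemble formally, for two reasons.

First, the Coxeter structures that $G$ and $\check G$ put on the integral Weyl group of $\theta$ agree only after a conjugation, which depends on $\theta$. Second, the usual tools of Soergel theory are missing in the algebraic family. The D-modules are not holonomic, so $!$-extensions from Schubert cells are unavailable, and the $*$-extensions are not coherent. We will replace them by invertible objects indexed by the double affine braid group.

\subsection{Statement of main results}\label{ss:results}

\sss{}
For $\cC\in LG\md_\kappa$, let $\cC^\sharp$ be the category of weak $T$-invariants in $\cC^{I^+}$. It is a module over the \emph{universal affine Hecke category}
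\[ \cH_\kappa(G)=D_\kappa(I^+\bs LG/I^+)^{T\times T,\,\mathrm{weak}}. \]
The endomorphism ring of the unit of $\cH_\kappa(G)$ is $R=\mathcal O(\ft^*)$.

Let $\Lambda$ and $\check\Lambda$ be the character and cocharacter lattices of $T$, and let $W$ be the Weyl group. The group $\bW=(\check\Lambda\oplus\Lambda)\rtimes W$ acts on the plane $\check\Lambda_{\mathbb R}\oplus\Lambda_{\mathbb R}$ with reflection hyperplanes of real codimension two. The orbifold fundamental group $\bB$ of their complement is the double affine braid group, with its central parameter set to $1$. The rotation $(x,y)\mapsto(-y,x)$ identifies the groups $\bB$ for $G$ and $\check G$. This is Cherednik's duality \cite{Ch,Ion}.

\begin{thm}\label{t:A}
There is a homomorphism $\gamma\mapsto F_\gamma$ from $\bB$ to the group of isomorphism classes of invertible objects of $\cH_\kappa(G)$, and the $F_\gamma$ are compact generators. There is an equivalence of monoidal $\infty$-categories
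\[ \cH_\kappa(G)\simeq\cH_{-\ck}(\check G). \]
It induces $\ck:\ft^*\to\ft$ on the spectra of the endomorphism rings of the units, and Cherednik's duality on the objects $F_\gamma$.
\end{thm}

\sss{}\label{sss:depth}
The functor $\cC\mapsto\cC^\sharp$ is corepresented by $\mathcal U=D_\kappa(LG/I^+)^{T,\mathrm{weak}}$, and it commutes with colimits and with tensoring by categories \cite{Be,Ra2}. Hence its left adjoint $\mathcal U\otimes_{\cH_\kappa(G)}-$ is fully faithful. We write $LG\md^0_\kappa$ for the essential image, and call its objects \emph{of depth zero}. They are the representations generated by their $I^+$-invariants, cf.\ \cite{BZGO,Ya}.

Two depth zero representations are of special interest. The first is $\widehat{\mathfrak g}_\kappa\md^0$, the depth zero part $\mathcal U\otimes_{\cH_\kappa(G)}(\widehat{\mathfrak g}_\kappa\md)^\sharp$ of the category of Kac--Moody representations. The second is the Iwahori--Whittaker category $\Whit^0_\kappa(LG)$, recalled in Section \ref{ss:FLE}. It is the first step of Raskin's filtration of the Whittaker category of $LG$ \cite{Ra1}.

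\begin{thm}\label{t:B}
There is an equivalence of 2-categories
\[ \bL:LG\md^0_\kappa\simeq L\check G\md^0_{-\ck} \]
with the following properties.
\begin{enumerate}
\item $\cC^{I,\theta}\simeq\bL(\cC)^{\check I,\ck(\theta)}$ for all $\theta\in\ft^*$, functorially in $\cC$.
\item $\cC^{L^+G}\simeq\bL(\cC)^{L^+\check G}$, functorially in $\cC$.
\item $\bL(\widehat{\mathfrak g}_\kappa\md^0)\simeq\Whit^0_{-\ck}(L\check G)$ and $\bL(\Whit^0_\kappa(LG))\simeq\widehat{\check{\mathfrak g}}_{-\ck}\md^0$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not treat positive depth, degenerate levels, factorization structures, or parabolic induction. We make no claim of $t$-exactness. The equivalences depend on a few auxiliary choices, made in Sections \ref{s:soergel} and \ref{ss:FLE}.
\end{rem}

\sss{Related work}
Besides \cite{CDR,DLYZ}, the closest result is the tame local Betti correspondence of Dhillon and Taylor \cite{DT}. It allows varying monodromy in the classical correspondence, for constructible sheaves. Garland and Grojnowski \cite{GG}, and Varagnolo and Vasserot \cite{VV}, realized the double affine Hecke algebra by coherent sheaves on an affine Steinberg variety. It is expected that these categories for $G$ and $\check G$ are equivalent, see \cite{BBMY}. Theorem \ref{t:A} is a quantum form of that expectation; we do not prove its classical limit.

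Several ingredients come from earlier work. The Soergel functor, and the argument for its full faithfulness, are adapted from \cite{BY,DLYZ}. The colimit presentation of affine Hecke categories is due to Tao and Travkin \cite{TT}, and we follow the proof of Li, Nadler, Varshavsky and Yun \cite{LNVY}. For a finite-dimensional reductive group, our invertible objects are versions of the intertwining functors of \cite{BB,BR}, whose relation to affine Soergel bimodules was found by Dodd \cite{Do}. We do not use the main theorems of \cite{CDR} or \cite{DLYZ}.

\sss{}
The proof goes as follows. After localization at any point of $\ft^*$, the object $F_\gamma$ becomes a product of ordinary standard and costandard objects, which can be read off from the path $\gamma$. We use this to show that the paths near any horizontal or vertical slice of the plane generate a homotopy category of affine Soergel bimodules.

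The category $\cH_\kappa(G)$ is the colimit of the subcategories attached to certain vertical slices. Rotation turns them into horizontal slices for $\check G$, and this produces the functor. A uniqueness statement then shows that the functors in the two directions are mutually inverse.

\subsection{Applications}\label{ss:apps}

Parts (1) and (2) of Theorem \ref{t:B} determine the images of $D_\kappa(LG/(I,\theta))$ and $D_\kappa(LG/L^+G)$. Taking functors out of these objects gives the following.

\begin{cor}
Let $K$ be $(I,\theta)$ or $L^+G$, and let $\check K$ be $(\check I,\ck(\theta))$ or $L^+\check G$ respectively. Then
\[ D_\kappa(K\bs LG/K)\simeq D_{-\ck}(\check K\bs L\check G/\check K),\qquad
\widehat{\mathfrak g}_\kappa\md^{K}\simeq\Whit^0_{-\ck}(L\check G)^{\check K}. \]
The first equivalence is monoidal, and the second is linear over it.
\end{cor}

The first equivalence recovers the quantum Langlands dualities of \cite{DLYZ}. The second gives the fundamental local equivalences of \cite{CDR}, with no restriction on the level and compatibly with the Hecke actions.

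\section{The universal affine Hecke category}

This section collects the geometric input: the costandard objects, a computation on $\mathbb P^1$, and the colimit presentation.

\subsection{Notation}

\sss{}
Unless they are called additive, categories are presentable, stable and $k$-linear, and functors preserve colimits. We write $\Hom$ for the complex of morphisms and $\Hom^0$ for its zeroth cohomology. For loop group actions we follow \cite{Be,Ra2}.

\sss{}
Let $Q\subset\Lambda$ and $\check Q\subset\check\Lambda$ be the root and coroot lattices, and set $\Omega=\check\Lambda/\check Q$ and $\check\Omega=\Lambda/Q$. Put $V=\ft^*$ and $\kappa_\alpha=\kappa(\check\alpha,\check\alpha)/2$. The group $\bW$ acts on $V$ by
\[ (\check\mu,\lambda,w)\,v=wv+\kappa(\check\mu)+\lambda . \]
For a root $\alpha$ and $n,m\in\Z$, the reflection $s_{\alpha,n,m}=(n\check\alpha,m\alpha,s_\alpha)$ fixes the hyperplane $\check\alpha(v)=n\kappa_\alpha+m$. We write $t_\lambda$ for $(0,\lambda,1)$.

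The extended affine Weyl group $\widetilde W=\check\Lambda\rtimes W$ is both a subgroup and a quotient of $\bW$. Let $\ell(w)$ be the length of the image of $w\in\bW$ in $\widetilde W$. We identify $\Omega$ with the group of length zero elements of $\widetilde W$.

Let $A\subset\fa=\check\Lambda_{\mathbb R}$ be the fundamental alcove, cut out by the simple affine roots $\alpha_j(x)-n_j>0$ for $j\in S$. Set
\[ s_j=s_{\alpha_j,n_j,0},\qquad h_j(v)=\check\alpha_j(v)-n_j\kappa_{\alpha_j}. \]
A subset $J\subset S$ of finite type determines a facet of $A$, a finite group $W_J$, and a parahoric subgroup $\mathbf P_J$.

\subsection{Costandard objects}

\sss{}
Write $\cH=\cH_\kappa(G)$. Let $\cH_J$ and $\cH^\circ$ be the subcategories supported on $\mathbf P_J$ and on the neutral component. The unit $\one$ is compact and $\End(\one)=R$, so $R\md$ is a full monoidal subcategory of $\cH$. We normalize this identification so that $R$ acts on Verma modules through the highest weight.

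For $f\in R$, let $\one/f$ be the cone of $f$. For a closed point $v\in V$, let $\one_v$ correspond to the local ring $R_v$, and put $F_v=\one_v\star F$. An object $F$ vanishes if all the $F_v$ do.

We say that $F$ has \emph{type} $w\in\bW$ if $f\star\mathrm{id}=\mathrm{id}\star(f\circ w)$ in $\Hom^0(F,F)$ for all $f\in R$. Types multiply under convolution. If $F$ has type $w$, then $F_v\cong F\star\one_{w^{-1}v}$, and
\begin{equation}\label{e:type}
\Hom(\one,F)_v=0\quad\text{unless } wv=v .
\end{equation}

\sss{}
The category attached to the double coset of $\bar w\in\widetilde W$ is a sum of copies of $R\md$, indexed by the elements $w\in\bW$ above $\bar w$. The generator of the copy indexed by $w$ has type $w$. (The critical shift maps $\check\Lambda$ into $Q$, so it only relabels the copies.) Let $\nabla_w$ be the $*$-extension of this generator, placed in the heart. We use the following standard facts.
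\begin{enumerate}
\item[(H1)] $\nabla_1=\one$, and $\nabla_w\star\nabla_{w'}\cong\nabla_{ww'}$ if $\ell(ww')=\ell(w)+\ell(w')$. In particular $\nabla_w$ is invertible if $\ell(w)=0$. We put $X^\lambda=\nabla_{t_\lambda}$.
\item[(H2)] $\Hom(\one,\nabla_w)=0$ for $w\ne1$.
\item[(H3)] The $\nabla_w$ generate $\cH$, and those with $w\in\Lambda\rtimes W_J$ generate $\cH_J$.
\item[(H4)] Connected components and characters of the center of $G$ grade $\cH$ by $\Omega\times\check\Omega$. The degree of $\nabla_w$ is the class of $w$.
\end{enumerate}

\subsection{A rank one calculation}

The object $\nabla_{s_j}$ is a union of coherent lattices, each of which is invertible.

\begin{lem}\label{l:rank1}
For $j\in S$ and $r\in\mathbb R\setminus\Z$, there are objects $\sT_{j,r}\in\cH_{\{j\}}$ of type $s_j$, depending only on $\lceil r\rceil$, with the following properties.
\begin{enumerate}
\item $\nabla_{s_j}=\colim_{r\to\infty}\sT_{j,r}$, and for $m\in\Z$ there is an exact triangle
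\[ \sT_{j,m-1/2}\to\sT_{j,m+1/2}\to\one/(h_j-m)\star X^{m\alpha_j}. \]
\item $\sT_{j,r}\star\sT_{j,-r}\cong\one$.
\item $(\sT_{j,r})_v\cong(\nabla_{s_j})_v$ unless $h_j(v)$ is an integer greater than $r$. Similarly, $(\sT_{j,r})_v$ is inverse to $(\nabla_{s_j})_{s_jv}$ unless $h_j(v)$ is an integer less than $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ be a coordinate on $\mathbf P_{\{j\}}/I\cong\mathbb P^1$ vanishing at the closed cell. Objects of $\cH_{\{j\}}$ are equivariant modules over a family of twisted differential operators, which near $\xi=0$ is $D=R[\xi]\langle\partial\rangle$. If $R$ acts from the left, then $\nabla_{s_j}$ is $R[\xi^{\pm1}]\,\xi^{h_j}$ near $\xi=0$.

Let $\sT_{j,r}\subset\nabla_{s_j}$ be the subobject that is everything on the open cell and is generated by $\xi^{h_j-\lceil r\rceil}$ near $\xi=0$. There it equals $D/D(\xi\partial-h_j+\lceil r\rceil)$, which is coherent and flat over $R$. The union of these subobjects is $\nabla_{s_j}$. The quotient $\sT_{j,m+1/2}/\sT_{j,m-1/2}$ is the delta module over $R/(h_j-m)$. On the hyperplane $h_j=m$ the map $s_j^{-1}$ agrees with $t_{m\alpha_j}^{-1}$, which determines the weight of this quotient. This proves (1) and the first half of (3).

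The fiber of $\sT_{j,r}$ at $v$ is a rank one twisted D-module on the open cell, extended across $\xi=0$. By the presentation above, it is the $*$-extension unless $h_j(v)\in\Z_{>r}$, and the $!$-extension unless $h_j(v)\in\Z_{<r}$. Since $h_j(s_jv)=-h_j(v)$, the fiber of $F=\sT_{j,r}\star\sT_{j,-r}$ at $v$ is the convolution of a $*$-extension and a $!$-extension, in some order. This convolution is the delta module \cite{BB}, \cite[\S3]{LY}.

Convolution in $\cH_{\{j\}}$ preserves coherence, because the singular supports lie in the Steinberg variety, which is proper over both factors. So $F$ is coherent. Its restriction to the open cell has zero fibers, hence vanishes. Thus $F$ is a perfect complex of $R$-modules with all fibers equal to $k$, and $F\cong\one$. This proves (2), and the second half of (3) follows from the first.
\end{proof}

\subsection{The colimit presentation}

Let $\cD$ be the poset of finite type subsets of $S$. The next statement is a case of the Tao--Travkin theorem. We go through the argument of \cite{LNVY}, to check that it does not need $!$-extensions.

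\begin{prop}\label{p:TT}
The category $\cH^\circ$ is the colimit of the $\cH_J$, $J\in\cD$, in monoidal categories.
\end{prop}

\begin{proof}
Let $\cH'$ be the colimit. Since $\cD$ is contractible, an $\cH'$-module is a category $\cN$ with compatible actions of the $\cH_J$, and
\[ \cH^\circ\otimes_{\cH'}\cN=\colim_J\cH^\circ\otimes_{\cH_J}\cN. \]
It suffices to show that $\cN$ maps isomorphically to this colimit, since we may take $\cN=\cH'$.

For a finite Bruhat-closed subset $Y$ of the affine Weyl group, let $\cH_Y$ be the subcategory supported on $Y$, and put $\cE^Y_J=\cH_{YW_J}\otimes_{\cH_J}\cN$. For $Y=\{1\}$ this is the constant diagram $\cN$. So it is enough to show that $\colim\cE^Y\to\colim\cE^{Y'}$ is an equivalence when $Y'=Y\sqcup\{w\}$ is closed and $w\neq1$. Let $\cD'\subset\cD$ consist of those $J$ that meet the right descent set of $w$. For $J\in\cD'$ we have $YW_J=Y'W_J$, so $\cE^Y_J=\cE^{Y'}_J$.

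\emph{Step 1.} For $J\notin\cD'$ we claim that
\[
\begin{array}{ccc}
\mathcal A=\cH_Y\otimes_{\cH_\emptyset}\cH_J&\xrightarrow{\ i_*\ }&\mathcal A'=\cH_{Y'}\otimes_{\cH_\emptyset}\cH_J\\[2pt]
{\scriptstyle f}\big\downarrow&&\big\downarrow{\scriptstyle f'}\\[2pt]
\cH_{YW_J}&\xrightarrow{\ i_*\ }&\cH_{Y'W_J}
\end{array}
\]
is a pushout square. The element $w$ is minimal in $wW_J$, and $Y'W_J=YW_J\sqcup wW_J$. The functor $f'$ identifies the open quotients of the two rows, since the stacks $I^+\bs Iw\mathbf P_J/I^+$ and $I^+\bs\mathbf P_J/I^+$ differ by pro-unipotent gerbes. Moreover $f'$ is a smooth pullback followed by a proper pushforward. By base change, it commutes with the extension $j_*$ from the open part, and its right adjoint $f'^R$ satisfies $f'^Ri_*=i_*f^R$.

The pushout is the fiber product $\cH_{YW_J}\times_{\mathcal A}\mathcal A'$ along the right adjoints, and $\cH_{Y'W_J}$ maps to it by $b\mapsto(i^!b,f'^Rb)$. This sends $i_*b$ to $(b,i_*f^Rb)$ and $j_*q$ to $(0,j_*q)$. It preserves morphisms out of $i_*b$ by adjunction, and out of $j_*q$ because $f'j_*=j_*$. On both sides, every object is an extension of objects of these two kinds. The claim follows.

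\emph{Step 2.} Let $\mathcal G_J$ be the pushout of $\cE^Y_J\leftarrow\cE^Y_\emptyset\to\cE^{Y'}_\emptyset$, so that we have maps $\cE^Y\to\mathcal G\to\cE^{Y'}$. To each map of diagrams attach the square formed by the colimits over $\cD'$ and over $\cD$.

The poset $\cD'$ is contractible, since it retracts onto the nonempty subsets of the descent set. So the square of $\cE^Y\to\mathcal G$ is a pushout. By Step 1, the map $\mathcal G\to\cE^{Y'}$ is an equivalence outside the up-closed set $\cD'$, so its square is a pushout too. Hence the square of the composite is a pushout. The composite is an equivalence over $\cD'$, and we are done.
\end{proof}

\section{The double affine braid group}\label{s:braid}

We now attach invertible objects to braids, and prove the vanishing theorem on which the rest of the paper depends.

\subsection{Objects attached to paths}

\sss{}
Identify $\Lambda_{\mathbb R}$ with $\fa$ by a $W$-invariant inner product, and write points of $\bE=\check\Lambda_{\mathbb R}\oplus\Lambda_{\mathbb R}$ as $z=(x,y)=x+\ii y$. The reflection $s_{\alpha,n,m}$ fixes the complex hyperplane
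\[ H_{\alpha,n,m}=\{\alpha(x)=n,\ \check\alpha(y)=m\}. \]
Let $\bE^{\mathrm{reg}}$ be the complement of these hyperplanes. Fix $z_0=(x_0,y_0)$ with $x_0\in A$ and $-y_0$ in the fundamental alcove of $\check G$. An element of $\bB$ \emph{over} $w\in\bW$ is a homotopy class of paths from $z_0$ to $wz_0$ in $\bE^{\mathrm{reg}}$.

\sss{}
Fix a closed point $v\in V$. Call the wall $\alpha(x)=n$ of $\fa$ \emph{integral} if $m=\check\alpha(v)-n\kappa_\alpha$ is an integer. Let $\bE_v\subset\bE$ be the complement of the corresponding hyperplanes $H_{\alpha,n,m}$, that is, of those whose reflections fix $v$.

Choose a $\mathbb Q$-linear retraction $\re:k\to\mathbb Q$, and put
\[ u(x,y)=y+(\re\kappa)(x)-\re v. \]
On an integral wall we have $\check\alpha(u)=\check\alpha(y)-m$. So in the coordinates $(x,u)$, the space $\bE_v$ is the complement of the complexifications of the integral walls. We say that a path crosses the wall $\alpha(x)=n$ \emph{positively} if $\check\alpha(u)$ and the derivative of $\alpha(x)$ have opposite signs.

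If we remove the complexifications of all walls, the fundamental groupoid has a well-known presentation \cite{Sa,vdL}. It is generated by the positive crossings, and the relations say that positive minimal galleries with the same ends are equal. To pass to $\bE_v$, one adds the relation that two positive crossings of a non-integral wall, forth and back, cancel.

By Lemma \ref{l:rank1}, the object $(\nabla_w)_v$ is invertible relative to the idempotents $\one_v$ and $\one_{w^{-1}v}$. Moreover $(\nabla_{s_j}\star\nabla_{s_j})_v\cong\one_v$ if $h_j(v)\notin\Z$. In view of (H1), there is therefore a unique multiplicative assignment of an isomorphism class $N_v(\gamma)$ to each homotopy class of paths $\gamma$ in $\bE_v$ from $gz_0$ to $g'z_0$, where $g,g'\in\bW$, such that
\begin{equation}\label{e:N}
N_v(\gamma)=(\nabla_{g^{-1}g'})_{g^{-1}v}\quad\text{if $\gamma$ is a positive minimal gallery.}
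\end{equation}
It satisfies $N_{gv}(g\gamma)=N_v(\gamma)$.

\begin{prop}\label{p:braid}
For $\gamma\in\bB$ over $w$, there is an invertible object $F_\gamma$ of type $w$, unique up to isomorphism, such that $(F_\gamma)_v\cong N_v(\gamma)$ for all $v$. We have $F_\gamma\star F_{\gamma'}\cong F_{\gamma\gamma'}$.
\end{prop}

\begin{proof}
Represent $\gamma$ by a path whose projection to $\fa$ crosses walls transversally and one at a time. This gives an expression $w=s_{j_1}\cdots s_{j_p}\tau$ with $\ell(\tau)=0$. Translate the $l$-th crossing point by $(s_{j_1}\cdots s_{j_{l-1}})^{-1}$ to a point $(x,y)$, and put $r_l=\check\alpha_{j_l}(y)\notin\Z$. Define
\[ F_\gamma=\sT_{j_1,r_1}\star\dots\star\sT_{j_p,r_p}\star\nabla_\tau . \]
Consider a crossing out of $A$ through the wall $j$, at height $r$. If the wall is integral, the crossing is positive exactly when $h_j(v)<r$. So Lemma \ref{l:rank1}(3) says that $(\sT_{j,r})_v$ is the value of $N_v$ on this crossing. Hence $(F_\gamma)_v\cong N_v(\gamma)$.

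For uniqueness, let $F$ be invertible with $F_v\cong\one_v$ for all $v$, and put $L=\Hom(\one,F)$. The evaluation map $L\otimes_R\one\to F$ is an isomorphism after every localization, hence an isomorphism. As $F$ is compact, $L$ is perfect. So $L$ is a line bundle on $V$, and $F\cong\one$. Multiplicativity follows from uniqueness.
\end{proof}

The $\sT_{j,r}$ and the $\nabla_\tau$ with $\ell(\tau)=0$ are among the $F_\gamma$. By (H3) and Lemma \ref{l:rank1}(1), the $F_\gamma$ are compact generators of $\cH$.

\subsection{Slices}\label{ss:slices}

\sss{}
A \emph{slice} is a subspace $P\subset\bE$ of the form $\{y=y_P\}$ (horizontal) or $\{x=x_P\}$ (vertical). Let $\bW_P\subset\bW$ be generated by the reflections and translations that preserve $P$. These reflections are the ones whose hyperplanes meet $P$. Because $\kappa$ is nondegenerate, the translations in $\bW_P$ act freely on $V$. So \emph{$\bW_P$ acts faithfully on $V$, with finite stabilizers}.

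Put $z_P=(x_0,y_P)$ or $(x_P,y_0)$ respectively. The group $\bW_P$ acts on $P$ as an extended affine Weyl group, and the alcove of $z_P$ gives it a length function. Let $S_P$ be its set of simple reflections and $\Omega_P$ its group of length zero elements.

The set $\{x=x_0\}\cup\{y=y_0\}$ is contractible and lies in $\bE^{\mathrm{reg}}$, so $z_P$ can serve as a base point for $\bB$. For $w\in\bW_P$, let $\sigma_w\in\bB$ be the path
\begin{equation}\label{e:sigma}
t\mapsto z_P+td-\ii\epsilon t(1-t)d,\qquad d=wz_P-z_P,\quad 0<\epsilon\ll1 .
\end{equation}
These are the positive lifts for the complexified arrangement of $\bW_P$, so $\sigma_w\sigma_{w'}=\sigma_{ww'}$ when the lengths in $\bW_P$ add. They generate the subgroup $\bB_P$ of classes of paths in a thin neighborhood of $P$. Put $E_w=F_{\sigma_w}$, and let $\cH_P\subset\cH$ be generated by the $F_\gamma$ with $\gamma\in\bB_P$.

\sss{}
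For $J\in\cD$, let $P_J$ be a vertical slice through the facet $J$ of $A$. Then $\bW_{P_J}=\Lambda\rtimes W_J$. The group $\bB_{P_J}$ consists of the classes of paths whose projections stay in the open star of the facet. So these groups increase with $J$, and together they generate the kernel of $\bB\to\Omega$. By (H3) and Lemma \ref{l:rank1}(1), we have $\cH_{P_J}=\cH_J$.

\sss{}
For $s\in S_P$, let $h_s\in R$ be an affine equation of $V^s$. By a \emph{wall triangle} for $s$ we mean an exact triangle
\begin{equation}\label{e:wall}
E_s^{-1}\to E_s\xrightarrow{\ \varepsilon\ }\one/h_s .
\end{equation}
Wall triangles exist. Indeed, $\sigma_s$ is a half-turn about the hyperplane of $s$. That hyperplane is a $\bW$-translate of some $H_{\alpha_j,n_j,m}$, so $\sigma_s$ is conjugate in $\bB$ to the half-turn about the latter that passes at height $m+1/2$. This half-turn has object $\sT_{j,m+1/2}\star X^{-m\alpha_j}$, and its inverse has object $\sT_{j,m-1/2}\star X^{-m\alpha_j}$. So we may conjugate the triangle of Lemma \ref{l:rank1}(1).

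\subsection{The vanishing theorem}

For Rouquier complexes, the analogue of the next statement is a case of the formula proved in \cite{LW}. The point here is that it holds for both kinds of slices.

\begin{thm}\label{t:vanish}
For every slice $P$ and every $w\ne1$ in $\bW_P$, we have $\Hom(\one,E_w)=0$.
\end{thm}

\begin{proof}
We check this at each closed point $v$. By \eqref{e:type} we may assume $wv=v$. Then $w$ preserves $\bE_v$. Call a path in $\bE_v$ from a point $z$ to $wz$ a \emph{twisted loop}. A homotopy through twisted loops changes $N_v$ by a conjugation, which does not affect whether there are morphisms from the unit. By \eqref{e:N} and (H2), it is enough to deform $\sigma_w$ to a twisted loop whose projection to $\fa$ is a segment, and which crosses all integral walls positively.

\emph{Step 1.} The stabilizer of $v$ in $\bW_P$ is finite, so it fixes a point $p\in P$. Every hyperplane that meets $P$ and is removed from $\bE_v$ contains $p$, as its reflection lies in this stabilizer. So we may shrink the path \eqref{e:sigma} towards $p$. It now lies in a small ball about $p$, in which all removed hyperplanes pass through $p$.

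\emph{Step 2.} Multiplication by unit complex numbers, centered at $p$, commutes with $w$ and preserves those hyperplanes. After such a rotation the loop has the form
\[ t\mapsto p+e+td-\ii\epsilon t(1-t)d\qquad\text{with } e,d\in\fa . \]

\emph{Step 3.} An integral wall may pass through the projection of $p$ although its hyperplane misses $p$. To get rid of such walls, let $b=u(p)$, regarded as a real vector in $\fa\subset\bE$. It is fixed by the linear part of $w$, and it is parallel to every removed hyperplane through $p$. So we may replace $p$ by $p'=p+\eta b$ for a small $\eta>0$, and shrink the loop again.

An integral wall $\alpha(x)=n$ through the projection of $p'$ contains the projection of $p$ and satisfies $\alpha(b)=0$. Hence its hyperplane contains $p$ and $p'$. Only such integral walls are crossed by the loop, and at a crossing we have $\check\alpha(u)=-\epsilon t(1-t)\check\alpha(d)$. So all these crossings are positive. A small perturbation of $e$ puts the end points over open alcoves.
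\end{proof}

\subsection{The dual group}\label{ss:dual}

Write $\check\cH=\cH_{-\ck}(\check G)$. Multiplication by $\ii$, that is, $(x,y)\mapsto(-y,x)$, identifies the space $\bE$ for $G$ with the one for $\check G$. It matches the lattices and the hyperplanes, and it takes $z_0$ to a point over the fundamental alcove of $\check G$. The translation $(\check\mu,\lambda)$ becomes $(-\lambda,\check\mu)$, which acts on $\ft$ at level $-\ck$ by
\[ \ck(\lambda)+\check\mu=\ck(\kappa(\check\mu)+\lambda). \]
So $\ck:V\to\ft$ is equivariant.

From now on we identify $\bW$, $\bB$ and $R$ for the two groups in this way. Horizontal and vertical slices are interchanged, while formula \eqref{e:sigma} is unchanged. Thus every slice $P$ has one group $\bW_P$, one family of braids $\sigma_w$, and objects $E_w$ in both $\cH$ and $\check\cH$.

\section{Soergel functor}\label{s:soergel}

We construct monoidal functors from $\cH$ and $\check\cH$ to a common category of bimodules, and use them to describe the categories $\cH_P$.

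\subsection{The affine Whittaker module}

\sss{}\label{sss:W}
Let $I_\infty$ be the opposite Iwahori subgroup at $\infty\in\mathbb P^1$. Let $\phi:I_\infty^+\to\mathbb G_a$ be a character that is nontrivial on each simple affine root group. Twisted D-modules on the stack of $G$-bundles on $\mathbb P^1$, with full level structures at $0$ and $\infty$, carry commuting actions of the two loop groups. Let $\cW$ be obtained by taking $(I^+_\infty,\phi)$-invariants at $\infty$ and applying $\sharp$ at $0$.

Each Birkhoff stratum that is not open has a stabilizer on which $\phi$ is nontrivial, as in \cite{BY} and \cite[\S6.1]{DLYZ}. So $\cW$ is supported on the open strata, and it is a sum of copies of $D(T)^{T,\mathrm{weak}}=R\md$ indexed by $\Omega$.

Let $M\subset G(k[t^{\pm1}])$ be the stabilizer of $(T,I_\infty,\phi)$. It is an abelian extension of $\Omega$ by the center $Z=Z(G)(k)$, by \cite[\S3.6]{DLYZ}. A twisting is canonically trivial on a discrete group, so $M$ acts on $\cW$ from $\infty$, commuting with $\cH$. It permutes the summands transitively. The subgroup $Z$ acts through the level structure at $0$, so its action is trivialized by the weak $T$-equivariance.

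\sss{}
Let $M_0\subset M$ be the preimage of $\Omega_\tors$, and put $\Gamma=M_0/Z^\circ$. This finite abelian group is an extension
\begin{equation}\label{e:Gamma}
0\to Z/Z^\circ\to\Gamma\to\Omega_\tors\to0,\qquad (Z/Z^\circ)^*=\check\Omega_\tors .
\end{equation}
The extension need not split, so we cannot simply divide $\cW$ by $\Omega$. Instead we compare it with its analogue for $\check G$.

\begin{lem}\label{l:Gamma}
The sequence \eqref{e:Gamma} is Pontryagin dual to its analogue for $\check G$, with the standard pairings up to sign. The group $\Gamma$ has an automorphism inducing $1$ on $Z/Z^\circ$ and $-1$ on $\Omega_\tors$.
\end{lem}

\begin{proof}
Everything is defined over $\overline{\mathbb Q}$, so we may take $k=\mathbb C$. Let $x_*\in\check Q_{\mathbb Q}$ be the point at which the simple affine roots of each simple factor take equal values. Regard $d\phi$ as an element of $\mathfrak g[t^{\pm1}]$, and let $\mathsf e\in\mathfrak g$ be its value at $t=1$.

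The elements of $M_0$ fix $x_*$. So conjugation by $t^{\pm x_*}$ identifies $M_0$ with the group of $g\in G$ that centralize both $\mathsf e$ and $\mathsf c=\exp(2\pi\ii x_*)$. Up to sign, the map to $\Omega=\pi_1(G)$ is the commutator of lifts of $g$ and $\mathsf c$ to the universal cover. By Kostant \cite{Ko}, the centralizer of $\mathsf e$ is a maximal torus, on which $\mathsf c$ acts as a Coxeter element $c$. Therefore
\[ M_0\cong T^c=\{\zeta\in\ft:(1-c)\zeta\in\check\Lambda\}/\check\Lambda,\qquad\Gamma=\pi_0(T^c), \]
and $\zeta$ maps to $\pm(1-c)\zeta\in\Omega$.

The character group of $T^c$ is $\Lambda/(1-c)\Lambda$, and $1-c$ identifies $\pi_0(\check T^c)$ with its torsion subgroup. So $\langle\zeta,(1-c)\check\zeta\rangle\in\mathbb Q/\Z$ is a perfect pairing of $\pi_0(T^c)$ with $\pi_0(\check T^c)$. When $\zeta$ is central, it is the standard pairing of $Z$ with $\check\Omega$. It also equals $-\langle c^{-1}(1-c)\zeta,\check\zeta\rangle$, so when $\check\zeta$ is central it is minus the standard pairing. This proves the first claim.

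For the second, take $n\in W$ with $ncn^{-1}=c^{-1}$. It acts on $T^c$ and fixes $Z$. As $W$ acts trivially on $\Omega$, the class of $(1-c)n\zeta=-nc^{-1}(1-c)\zeta$ is minus that of $(1-c)\zeta$.
\end{proof}

\subsection{A common target}

Fix retractions $\Omega\to\Omega_\tors$ and $\check\Omega\to\check\Omega_\tors$. Let $[w]\in\Omega_\tors\times\check\Omega_\tors$ be the resulting class of $w\in\bW$.

\begin{prop}\label{p:V}
There is a semisimple monoidal category $\cF$, with invertible simple objects $\delta_\chi$ indexed by $\chi\in\Omega_\tors\times\check\Omega_\tors$, and there are monoidal functors
\[ \bV:\cH\to\cB\leftarrow\check\cH:\bV,\qquad\cB=\cF\otimes R\bimod, \]
with the following properties. Let $R_w\in\cB$ be the tensor product of $\delta_{[w]}$ with the functions on the graph of $w$.
\begin{enumerate}
\item Both functors induce the identity of $R=\Hom^0(\one,\one)$.
\item Both functors send $F_\gamma$ to $R_w$, for $\gamma$ over $w$.
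\item The assignment $\omega\mapsto R_\omega$ has a monoidal structure on $\Omega\subset\bW$, and likewise on the group of length zero elements of the extended affine Weyl group of $\check G$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} The second retraction determines a complement $\Gamma_1$ to $Z^\circ$ in $Z$. As $Z^\circ$ is divisible, we may lift $\Gamma$ to a subgroup of $M$ containing $\Gamma_1$. As $M$ is abelian, we may also lift the kernel $\Omega'$ of the first retraction, which is free abelian. By Section \ref{sss:W},
\[ \cW^{\Omega'}\simeq\Vect_{\Gamma/\Gamma_1}\otimes R\md \]
as categories with $\Gamma$-action. Put $\cF=\End_\Gamma(\Vect_{\Gamma/\Gamma_1})$. Its simple objects are indexed by $\Gamma/\Gamma_1\times\Gamma_1^*=\Omega_\tors\times\check\Omega_\tors$.

The action of $\cH$ on $\cW^{\Omega'}$ defines $\bV$, and (1) is clear. An object $\nabla_w$ with $\ell(w)=0$ acts by changing the level structure at $0$ and tensoring with a character of $T$. So it goes to $R_w$, if we label the simple objects of $\cF$ with suitable signs. The action of $\Gamma/\Gamma_1$ on itself by translations gives (3) for $\Omega$.

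\emph{Step 2.} An invertible object of $\cB$ is indecomposable, and an invertible complex of $R$-bimodules is a shift of the graph of an automorphism \cite{RZ}. So $\bV(\sT_{j,r})$ is a shift of $\delta_\chi\star R_{s_j}$ for some $\chi$. In the triangle of Lemma \ref{l:rank1}(1), the third term goes to a nonzero torsion module in degree zero, with trivial label. Hence the first map goes to multiplication by a nonzero function, and the shift and the label $\chi$ are both trivial. This proves (2) for $\cH$.

\emph{Step 3.} The same construction for $\check G$ gives a category $\check\cF$. Taking invariants identifies categories with $\Gamma$-action and modules over $\Rep\Gamma=\Vect_{\Gamma^*}$. It sends $\Vect_{\Gamma/\Gamma_1}$ to $\Rep\Gamma_1=\Vect_{\Gamma^*/\Gamma_1^\perp}$. By Lemma \ref{l:Gamma} this gives a monoidal equivalence $\cF\simeq\check\cF$, which matches the two factors of the label group up to signs. The automorphism of $\Gamma$ from the lemma, together with $-1$, lets us correct both signs.
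\end{proof}

\subsection{Soergel bimodules along a slice}

Let $P$ be a slice and $s\in S_P$. Given a wall triangle \eqref{e:wall}, let $\sB$ be the fiber of $\one\oplus E_s\to\one/h_s$. We call $\sB$ a \emph{wall object}. It fits into exact triangles
\begin{equation}\label{e:B}
\one\to\sB\to E_s,\qquad E_s^{-1}\to\sB\to\one ,
\end{equation}
and $\bV(\sB)\cong R\times_{R/h_s}R_s\cong R\otimes_{R^s}R$.

Let $\cT_P\subset\cH_P$ be the full additive monoidal subcategory generated by all wall objects and by the $E_\omega$ for $\omega\in\Omega_P$. Its image under $\bV$ consists of Bott--Samelson bimodules for $\bW_P$. In particular, the image is the same for $\cH$ and for $\check\cH$.

\begin{prop}\label{p:pure}
For $\tau,\tau'\in\cT_P$, the complex $\Hom(\tau,\tau')$ is concentrated in degree zero, and $\bV$ identifies it with $\Hom^0(\bV\tau,\bV\tau')$.
\end{prop}

\begin{proof}
A wall object is dualizable, and its dual again fits into triangles of the form \eqref{e:B}. Let $\sB$ be any object with these triangles. Then $E_w\star\sB$ is an extension of $E_w$ and $E_{ws}$, in some order: use the first triangle if $ws>w$, and the second if $ws<w$. Hence $C=\tau^\vee\star\tau'$ has a finite filtration with quotients of the form $E_w$.

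By Theorem \ref{t:vanish}, $L=\Hom(\one,C)=\Hom(\tau,\tau')$ is a finite free $R$-module in degree zero. Moreover the cone $C'$ of $L\otimes_R\one\to C$ is filtered by objects $E_w$ with $w\ne1$. So we have a short exact sequence
\[ 0\to L\to\bV C\to\bV C'\to0 \]
in the heart of $\cB$. Since $\bW_P$ acts faithfully on $V$, we have $\Hom^0(R,R_w)=0$ for $w\ne1$. Therefore $L=\Hom^0(R,\bV C)=\Hom^0(\bV\tau,\bV\tau')$.
\end{proof}

By \eqref{e:B}, the objects of $\cT_P$ are compact generators of $\cH_P$. So the proposition identifies $\cH_P$ with the ind-completion of the bounded homotopy category of $\cT_P$. The universal property of the latter \cite[\S3]{LMRSW} gives the following.

\begin{cor}\label{c:univ}
For any monoidal category $\cC$, restriction identifies monoidal functors $\cH_P\to\cC$ with additive $k$-linear monoidal functors $\cT_P\to\cC$.
\end{cor}

\section{Equivalence of dual Hecke categories}

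Let each of $\cH_1,\cH_2$ be either $\cH$ or $\check\cH$. Call a monoidal functor $\Phi:\cH_1\to\cH_2$ \emph{admissible} if it is equipped with a monoidal isomorphism $\bV\circ\Phi\simeq\bV$, and if $\Phi(F_\gamma)\cong F_\gamma$ for all $\gamma\in\bB$. We use the same word for functors out of $\cH_{1,P}$ or $\cH_1^\circ$, imposing the last condition on the corresponding subgroup of $\bB$.

\begin{thm}\label{t:rigid}
The space of admissible functors $\cH_1\to\cH_2$ is contractible.
\end{thm}

\begin{proof}
By symmetry we may assume $\cH_1=\cH$. We write $\cT_{1,P}$ and $\cT_{2,P}$ for the categories $\cT_P$ in $\cH_1$ and $\cH_2$.

\emph{Step 1.} We claim that a monoidal functor $\Phi:\cH_{1,P}\to\cH_2$ over $\cB$ is admissible if and only if it sends $\cT_{1,P}$ into $\cT_{2,P}$.

An admissible functor preserves wall triangles, hence wall objects, and it preserves the $E_\omega$. Conversely, suppose that $\Phi(\cT_{1,P})\subset\cT_{2,P}$. By Proposition \ref{p:pure}, objects and morphisms of $\cT_{2,P}$ are determined by their images under $\bV$. So $\Phi$ preserves the $E_\omega$ and the wall objects. An injection $R\to R\otimes_{R^s}R$ with cokernel $R_s$ is unique up to a scalar. Hence $\Phi$ also preserves the cone $E_s$ of $\one\to\sB$. The braids $\sigma_s$ and $\sigma_\omega$ generate $\bB_P$, so the claim follows.

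\emph{Step 2.} By Step 1 and Corollary \ref{c:univ}, admissible functors $\cH_{1,P}\to\cH_2$ are the same as monoidal lifts of $\bV:\cT_{1,P}\to\cB$ along $\bV:\cT_{2,P}\to\cB$. By Proposition \ref{p:pure}, the latter functor induces equivalences on mapping spaces. The two functors have the same essential image. So the space of lifts is contractible.

\emph{Step 3.} By Proposition \ref{p:TT}, the space of monoidal functors $\cH_1^\circ\to\cH_2$ over $\cB$ is the limit over $J\in\cD$ of the analogous spaces for $\cH_{1,P_J}$. The groups $\bB_{P_J}$ increase with $J$, so restriction preserves admissibility. They generate the kernel of $\bB\to\Omega$, so a functor is admissible exactly when all its restrictions are. Thus the space of admissible functors $\cH_1^\circ\to\cH_2$ is a limit of contractible spaces, and is contractible.

\emph{Step 4.} For $\omega\in\Omega$, let $\gamma_\omega$ be the straight path from $z_0$ to $\omega z_0$, which lies over $A$. This is a homomorphism $\Omega\to\bB$. In either category, the objects $F_{\gamma_\omega}$ have endomorphisms $R$, and their images $R_\omega$ are pairwise non-isomorphic. So $\bV$ is fully faithful on the groupoid that they span. Hence the monoidal functor $\Omega\to\cB$ of Proposition \ref{p:V}(3) lifts uniquely to a monoidal functor $\omega\mapsto F_{\gamma_\omega}$, both in $\cH_1$ and in $\cH_2$.

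The first lift identifies $\cH_1$ with $\cH_1^\circ\rtimes\Omega$. An admissible functor out of $\cH_1$ must restrict to the second lift on $\Omega$. So it is the same as a homotopy fixed point for the conjugation action of $\Omega$ on the space of admissible functors $\cH_1^\circ\to\cH_2$. That space is contractible by Step 3, and hence so is its space of fixed points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
The first assertion was proved in Section \ref{s:braid}. By Theorem \ref{t:rigid} there are admissible functors $\cH\to\check\cH$ and $\check\cH\to\cH$. Both composites are admissible, and so are the identity functors. By the same theorem, the composites are isomorphic to the identities.
\end{proof}

\section{Applications to the quantum Langlands correspondence}

We now prove Theorem \ref{t:B}. By Section \ref{sss:depth}, depth zero representations are the same as $\cH$-modules. So an equivalence $\Phi:\check\cH\to\cH$ as above defines $\bL$. We have
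\[ \cC^{I,\theta}=\cC^\sharp\otimes_{R\md}\Vect, \]
where $R$ acts on $\Vect$ by evaluation at $\theta$. This gives part (1).

For the other parts we use the theorem of Ben-Zvi, Gunningham and Orem \cite{BZGO}: for a connected reductive group $L$ with maximal unipotent subgroup $N$, the bimodule $D(L/N)$ is a Morita equivalence between $D(L)$ and $D(N\bs L/N)$. It implies that if $\cC$ is a representation of the Levi quotient of $\mathbf P_J$, then its induction to $LG$ has depth zero and corresponds to the module $\cH\otimes_{\cH_J}\cC^\sharp$.

\subsection{Spherical invariants}

The functor of $L^+G$-invariants is corepresented by $\cH\otimes_{\cH_P}\Rep T$, where $P=\{x=0\}$ and $\Rep T=\Vect^\sharp$. We will describe this module in terms that are symmetric in $G$ and $\check G$.

Let $\bB_W$ be generated by the $\sigma_s$ for the simple reflections $s\in W$. Rotation about the origin shows that the slices $\{x=0\}$ and $\{y=0\}$ give the same braids $\sigma_s$. Let $\cH_W\subset\cH$ be generated by the corresponding wall objects. Then $\Phi$ identifies $\check\cH_W$ with $\cH_W$.

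Let $k_0\in\Rep T$ be the trivial representation, on which $R$ acts by evaluation at $0$. We have $E_s\star k_0=\nabla_s\star k_0=k_0[1]$, so $\cH_W$ acts on the copy of $\Vect$ generated by $k_0$. The two triangles \eqref{e:B} force $\sB\star k_0=0$. By the analogue of Corollary \ref{c:univ} for $\cH_W$, there is only one action on $\Vect$ that kills the wall objects and is evaluation at $0$ on $R$. So part (2) follows from the next lemma.

\begin{lem}
The functor $\cH_P\otimes_{\cH_W}\Vect\to\Rep T$ is an equivalence. Hence $L^+G$-invariants are corepresented by $\cH\otimes_{\cH_W}\Vect$.
\end{lem}

\begin{proof}
The inclusion $\cH_W\to\cH_P$ has a continuous right adjoint. It is $\cH_W$-linear, as $\cH_W$ is generated by compact dualizable objects. So the generator $n_0$ of $\Vect$ gives a compact object of the source with endomorphisms $k$. For $\lambda\ne\lambda'$, the objects $X^\lambda\star n_0$ and $X^{\lambda'}\star n_0$ have disjoint supports in $V$, so they are orthogonal. It remains to see that these objects generate.

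Let $\gamma\in\bB_P$ lie over $t_\lambda w$, with $w\in W$. Near $P$, the space $\bE_v$ for $v=0$ is the complement of the hyperplanes through the origin. So the localization of $X^{-\lambda}\star F_\gamma$ at $0$ is that of some $F_\beta$ with $\beta\in\bB_W$. Hence $F_\gamma\star n_0$ is a shift of $X^\lambda\star n_0$.
\end{proof}

\subsection{Modules of rank one}

To compare the Kac--Moody and Whittaker models, we need a uniqueness statement. A $k^\times$-valued 2-cocycle on $\Omega_P$ can be used to rescale the monoidal structure of any functor out of $\cH_P$. We call this \emph{twisting}.

\begin{lem}\label{l:rankone}
Let $\bV_1,\bV_2:\cH_P\to R\bimod$ be monoidal functors. Suppose that both induce the identity of $R$, and that both send $F_\gamma$ to the graph of $w$ for $\gamma\in\bB_P$ over $w$. Then $\bV_1$ is isomorphic to a twist of $\bV_2$.
\end{lem}

\begin{proof}
\emph{Step 1.} After tensoring with the fraction field of $R$, the category $\cH_P$ becomes semisimple with simple objects $E_w$, and $F_\gamma$ depends only on $w$. The isomorphisms $\bV_1F_\gamma\to\bV_2F_\gamma$ form a $k^\times$-torsor. Generic isomorphisms identify these torsors for all $\gamma$ over a given $w$, because both functors send $E_s^{-1}\to E_s$ to multiplication by $h_s$ up to a scalar. Under convolution the torsors form a central extension $\widehat\bW$ of $\bW_P$ by $k^\times$. A homomorphic section is a generic monoidal isomorphism from $\bV_1$ to $\bV_2$.

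\emph{Step 2.} By Theorem \ref{t:vanish} and \eqref{e:wall}, we have $\Hom(E_s,\one)=\Hom(\one,E_s^{-1})=R/h_s[-1]$. So $\Hom^0(E_s,\one/h_s)=R/h_s$. The map $\varepsilon$ in a wall triangle is a generator, since $\bV_1(\varepsilon)$ is surjective. Thus $\varepsilon$ is unique up to $k^\times$. Let $\hat s\in\widehat\bW$ be the unique lift of $s$ that intertwines $\bV_1(\varepsilon)$ and $\bV_2(\varepsilon)$.

The dual of a wall triangle is a wall triangle, and the lift that it defines is $\hat s^{-1}$. Hence $\hat s^2=1$. Next suppose that $gs=s'g$, with $s,s'\in S_P$ and the lengths adding. Conjugation by $E_g$ takes a wall triangle for $s$ to one for $s'$. So $\hat g\hat s\hat g^{-1}=\hat s'$ for any lift $\hat g$ of $g$. This includes the braid relations, and the case $g\in\Omega_P$.

\emph{Step 3.} By Step 2, the $\hat s$ generate a normal subgroup of $\widehat\bW$ that maps isomorphically to the Coxeter part of $\bW_P$. So $\widehat\bW$ is pulled back from $\Omega_P$. After twisting, it has a section extending $s\mapsto\hat s$. The resulting generic isomorphism takes $\bV_1E_\omega$ onto $\bV_2E_\omega$. It also takes $\bV_1\sB=R\times_{R/h_s}\bV_1E_s$ onto $\bV_2\sB$. So it restricts to a monoidal isomorphism on $\cT_P$, and Corollary \ref{c:univ} applies.
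\end{proof}

\subsection{Kac--Moody and Whittaker models}\label{ss:FLE}

\sss{}
Choose $y_P\in-\rho+\Lambda$ in the closure of the alcove containing $y_0$, and let $P=\{y=y_P\}$. The group $\bW_P$ is the full stabilizer of $P$, and it is isomorphic to $\widetilde W$. For $\check G$, the slice $P$ is a vertical slice $P_J$, through a special point that differs from $\rho$ by a cocharacter of $\check T$.

Let $U\subset\check{\mathbf P}_J$ be the preimage of a maximal unipotent subgroup of the Levi quotient, with a nondegenerate character $\psi$. By definition,
\[ \Whit^0_{-\ck}(L\check G)=D_{-\ck}(L\check G)^{U,\psi}. \]
The pair $(U,\psi)$ is conjugate to the first pair in Raskin's filtration \cite{Ra1}. The corresponding module is
\[ \check\cW=\check\cH\otimes_{\check\cH_P}\check\cW_P, \]
where $\check\cW_P\simeq R\md$ is the Whittaker module of the Levi quotient. Let $\sW$ be its generator. Step 2 of the proof of Proposition \ref{p:V} shows that the action on $\check\cW_P$ satisfies the hypotheses of Lemma \ref{l:rankone}.

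\sss{}
Put $\mathcal K=(\widehat{\mathfrak g}_\kappa\md)^\sharp$. Let $\sM_0\in\mathcal K$ be the universal Verma module, induced from the trivial representation of $\mathrm{Lie}\,I^+$. The objects $X^\lambda\star\sM_0$ are compact generators. Morphisms from $\sM_0$ to a module are given by the weight zero part of its $\mathrm{Lie}\,I^+$-cohomology \cite{Ra1,Ra2}. Set $\sM=X^{y_P+\rho}\star\sM_0$.

\begin{lem}\label{l:KM}
\begin{enumerate}
\item $\End(\sM)=R$. For $\lambda\in\Lambda$, we have $\Hom(\sM,X^\lambda\star\sM)_v=0$ unless $\ck(v-y_P-\lambda/2,\lambda)\in\Z_{\ge0}$.
\item $F_\gamma\star\sM\cong\sM$ for all $\gamma\in\bB_P$.
\end{enumerate}
\end{lem}

\begin{proof}
After conjugating by $X^{y_P+\rho}$, it suffices to prove both statements for $\sM_0$ and the slice $y=-\rho$.

(1) The cochain complex computing $\Hom(\sM_0,X^\lambda\star\sM_0)$ is graded by loop rotation, in degrees $n\ge0$. The Sugawara operator $L_0$ acts on a highest weight vector of weight $v$ by $\Delta(v)=\ck(v,v+2\rho)/2$. By the usual Casimir argument \cite[Chapter 3]{Ku}, the cohomology of the part of degree $n$ is killed by the function
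\[ \Delta(v)-\Delta(v-\lambda)-n=\ck(v+\rho-\lambda/2,\lambda)-n . \]
This gives the vanishing. For $\lambda=0$ only $n=0$ survives, and that part of the complex is the highest weight line $R$.

(2) A length zero element $\omega\in\Omega_P$ acts on $V$ by the dot action. So $E_\omega$ twists a module by an automorphism of $\widehat{\mathfrak g}_\kappa$ that preserves $I$, and it fixes $\sM_0$.

For a simple reflection, $E_s=\sT_{j,m+1/2}\star X^{-m\alpha_j}$ with $m=-\check\alpha_j(\rho)$. The function $c=h_j-m-1$ is the $j$-th simple affine coroot, evaluated on the highest weight. The module $\sM_0$ is induced from the universal Verma module of the Levi quotient of $\mathbf P_{\{j\}}$. Convolving the latter with $E_s$ gives $R\Gamma(\mathbb P^1,E_s)$, as in \cite{BB}.

Use the notation of Lemma \ref{l:rank1}. On the open cell, the sections of $E_s$ are spanned by the $\xi^{c-n}$ for $n\ge0$, and $\xi^c$ is the highest weight vector. Near $\xi=0$ they are spanned by the $\xi^{c+n}$ and the $\partial^n\xi^c$. So $H^1$ vanishes, and $H^0$ is the free $R$-module on the $\partial^n\xi^c$. This is the universal Verma module.
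\end{proof}

\sss{}
By Lemma \ref{l:KM}, the object $\sM$ generates an $\cH_P$-submodule of $\mathcal K$ that satisfies the hypotheses of Lemma \ref{l:rankone}. So, after a twist, $\Phi$ identifies this submodule with $\check\cW_P$.

The group $\Omega_P$ maps isomorphically onto the first factor of the grading group $\Omega\times\check\Omega$ of (H4). So the cocycle can be absorbed into the monoidal structure of $\Phi$. For the second half of part (3) we exchange the roles of $G$ and $\check G$, and the cocycle then lives on the second factor. The two twists are therefore independent, and neither affects parts (1) and (2).

We obtain an $\check\cH$-linear functor
\[ \Psi:\check\cW\to\mathcal K,\qquad\Psi(\sW)=\sM. \]
The following proposition, and its counterpart with the two groups exchanged, complete the proof of Theorem \ref{t:B}.

\begin{prop}
The functor $\Psi$ is an equivalence.
\end{prop}

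\begin{proof}
\emph{Step 1.} The functor sends the compact generators $F_\gamma\star\sW$ to the compact generators $F_\gamma\star\sM$. As the $F_\gamma$ are invertible, it suffices to show that $\Hom(\sW,N)\to\Hom(\sM,\Psi N)$ is an isomorphism for all $N$. By (H3) we may take $N=\check\nabla_w\star\sW$, where $\check\nabla_w$ is a costandard object for $\check G$.

If $w\in\bW_P$, then $N$ lies in $\check\cW_P$ and the claim holds by construction. Otherwise $N$ is a $*$-extension from a double coset disjoint from $\check{\mathbf P}_J$, so $\Hom(\sW,N)=0$. It remains to prove that
\[ \Hom(\sM,\Phi(\check\nabla_w)\star\sM)_v=0\qquad\text{for } w\notin\bW_P \text{ and all } v. \]

\emph{Step 2.} We have $wP=P+\ii\lambda$ for some nonzero $\lambda\in\Lambda$. Write $wz_0=(x_1,y_1)$. Moving $y_0$ inside its alcove, we may assume it is close to $y_P$. Then $d=y_1-y_0$ is close to $\lambda$. Choose $\check\mu\in\check\Lambda$ with direction close to that of $d$, so that $\langle\check\mu,\lambda\rangle>0$.

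For a large integer $n$, let $\gamma$ be the broken line
\[ (x_0,y_0)\to(x_0+n\check\mu,y_0)\to(x_0+n\check\mu,y_1)\to(x_1,y_1). \]
Only the middle segment crosses walls of $\check G$. It moves in the direction $\ii d$, and it is displaced far in the direction $-\ii\cdot\ii d=d$. So for fixed $v$ and large $n$, it is a positive minimal gallery for $\check G$. By \eqref{e:N} and Proposition \ref{p:braid}, we get $\Phi(\check\nabla_w)_v\cong(F_\gamma)_v$.

\emph{Step 3.} The first segment of $\gamma$ stays near $P$, and the last stays near $wP$. The middle one crosses no wall of $G$. Hence
\[ F_\gamma\cong F_\beta\star X^\lambda\star F_{\beta'} \]
with $\beta,\beta'\in\bB_P$, where $\beta$ lies over the translation by $n\check\mu$. By Lemma \ref{l:KM}(2),
\[ \Hom(\sM,F_\gamma\star\sM)_v\cong\Hom(\sM,X^\lambda\star\sM)_{v-n\kappa(\check\mu)} . \]
By Lemma \ref{l:KM}(1), this vanishes unless
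\[ \ck(v-y_P-\lambda/2,\lambda)-n\langle\check\mu,\lambda\rangle \]
is a nonnegative integer. That fails for large $n$.
\end{proof}

\end{document}
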